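# Optimal query time in almost linear space for two-point $L_1$ shortest paths and planar distance oracles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\varepsilon>0$, we preprocess a polygonal domain with $n$ vertices and $h$ holes in $O(n+h^{1+\varepsilon})$ time so that exact two-point $L_1$ shortest path queries take $O(\log n)$ time. Previous structures with polylogarithmic query time used space at least quadratic in $h$. The same method gives an exact distance oracle for weighted undirected planar graphs with constant query time and $O(n^{1+\varepsilon})$ space and preprocessing time. For weighted planar digraphs it gives constant query time with $O(n^{4/3+\varepsilon})$ space and preprocessing time.

## 1. Introduction

### Previous results

Let $\mathcal P$ be a polygon with $h$ disjoint holes and $n$ vertices in total. A *two-point query* asks for the $L_1$ length of a shortest path in $\mathcal P$ between two given points.

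| | Space | Query time |
|---|---|---|
| Chen, Klenk, Tu [6] | $O(n^2\log n)$ | $O(\log^2 n)$ |
| Chen, Inkulu, Wang [5] | $O(n+h^2\,4^{\sqrt{\log h}}\log h)$ | $O(\log n)$ |
| Wang [21] | $O(n+h^2\log^3h/\log\log h)$ | $O(\log n)$ |
| **This paper** | $O(n+h^{1+\varepsilon})$ | $O(\log n)$ |

The earlier structures store all pairwise distances of an auxiliary graph. That graph is not planar, so planar distance oracles cannot replace the table.

For weighted planar digraphs, Gawrychowski, Mozes, Weimann and Wulff-Nilsen [12] obtained $O(\log n)$ query time in $O(n^{3/2})$ space. Charalampopoulos et al. [3] obtained $\log^{2+o(1)}n$ query time in $n^{1+o(1)}$ space, and Mozes and Prigan [18] construct that oracle in $n^{1+o(1)}$ time.

To our knowledge, constant query time in truly subquadratic space was known only for *unweighted undirected* planar graphs. There the space bound is $O(n^{5/3+\varepsilon})$ [10], recently improved to $O(n^{3/2+\varepsilon})$ [11].

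### New results

Fix $\varepsilon>0$.

**Theorem 1.** A polygonal domain with $n$ vertices and $h$ holes can be preprocessed in $O(n+h^{1+\varepsilon})$ time and space so that the $L_1$ geodesic distance between any two query points is found in $O(\log n)$ time. A shortest path can then be listed in additional time linear in its number of segments.

**Theorem 2.** An undirected $n$-vertex planar graph with nonnegative edge lengths can be preprocessed in $O(n^{1+\varepsilon})$ time and space so that any exact distance is found in $O(1)$ time.

**Theorem 3.** For directed planar graphs with nonnegative lengths, $O(1)$ query time is achievable with $O(n^{4/3+\varepsilon})$ time and space.

All algorithms are deterministic and run on the real RAM. Constants depend on $\varepsilon$; in the query times the dependence is $2^{O(1/\varepsilon^2)}$. As in [5], polygon vertices have distinct $y$-coordinates, and a reported path may contain consecutive collinear segments.

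### Method

Shortest-path separators, used as in Thorup [20], reduce the problem to evaluating
$$\min_y\,\bigl(d(s,y)+d(y,t)\bigr)$$
over many points $y$ on a path. We split the path into $n^{\Omega(1)}$ blocks. The main new tool, Lemma 5, finds in constant time eight blocks, one of which contains a minimizer. A recursion of constant depth then finds the minimum.

The space stays small because, on a short block, most distance functions are translates of a few. To show this we adapt the multiple-source shortest path technique of Klein [15], in the form given by Das et al. [8], to drawings with crossings.

We also borrow the following ideas.

- Recursing on a constant number of candidates appears in [3].
- Our cell count is the VC-dimension argument of Li and Parter [17].
- Our pruning is in the spirit of inference from comparisons [13].
- The sparse graph of Lemma 9 is a variant of that of Clarkson, Kapoor and Vaidya [7].
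- The gateways in Section 5 follow [5, 6].

## 2. Shortlists in constant time

Let $B=[i,j]$ be an integer interval with $i<j$. The *steps* of a function $\delta:B\to\mathbb R$ are $\delta(y+1)-\delta(y)$ for $i\le y<j$, followed by the closing step $\delta(i)-\delta(j)$. We regard the steps as cyclically ordered.

Call $\delta$ *bitonic* if no four steps, in cyclic order, have signs $+,-,+,-$. A family of functions is *bitonic* if the difference of any two members is bitonic.

Split $B$ into consecutive intervals $B_1,\dots,B_k$, called *blocks*, with neighbouring blocks sharing an endpoint. Let $B_0$ be an extra block consisting of the closing step. Each step belongs to exactly one block.

The *$c$-th key* of a function is the sum of its steps in $B_c$, followed by the list of those steps. Keys are compared lexicographically. The *pattern* of $\delta=g-g'$ is the vector $\tau\in\{-,0,+\}^{k+1}$ that compares each key of $g$ with the same key of $g'$. It depends only on $\delta$ and has two properties.

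- **(P1)** If $\tau_c=0$, then $\delta$ is constant on $B_c$. Otherwise $B_c$ contains a step of sign $\tau_c$.
- **(P2)** If the steps in $B_c$ have nonzero sum, that sum has sign $\tau_c$.

**Lemma 4.** Given the pattern $\tau$ of a bitonic function and nine distinct block indices, one can find in $O(k)$ time two of them, $a\ne c$, such that
$$\max_{B_a}\delta\le\min_{B_c}\delta$$
for *every* bitonic $\delta$ with pattern $\tau$.

*Proof.* We mark at most four blocks so that $\delta$ is monotone along each maximal cyclic run of unmarked blocks. The marks and the directions will depend only on $\tau$.

Suppose both signs occur in $\tau$. By (P1), the $+$ entries are cyclically consecutive among the nonzero entries, and so are the $-$ entries. Mark the first and last block of each sign. There is no negative step strictly between the first and last $+$ block. Such a step would alternate with positive steps in those two blocks and a negative step in a $-$ block. Symmetrically, there is no positive step strictly between the first and last $-$ block. The remaining runs consist of zero blocks.

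Suppose instead that one sign is absent. The block sums add up to zero, so by (P2) they all vanish. Each nonzero block then contains steps of both signs, and bitonicity allows at most two such blocks. Mark them. Now $\delta$ is constant along each run.

In both cases at least five of the nine indices are unmarked, and there are at most four runs. Two of the indices therefore lie in the same run. ∎

For functions $f,g$ on $B$ and $1\le c\le k$, put
$$\mu_c(f,g)=\min_{y\in B_c}\bigl(f(y)+g(y)\bigr).$$

**Lemma 5 (shortlists).** Let $b,k\ge2$ and $D\ge1$ be integers. Let $G$ be a bitonic family of at most $b^D$ functions whose keys can be compared in constant time. After preprocessing $G$ in $|G|\,k^{O(D)}b^{O(1)}$ time, the following holds.

For an arbitrary function $f$, one can build a table using $k^{O(D)}b^{O(1)}$ time and evaluations of values $\mu_c(f,g)$. Given this table and any $g\in G$, one finds in $O(D)$ time at most eight indices, one of which minimizes $\mu_c(f,g)$.

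*Proof.* **The shared tree.** We build a tree whose nodes are subsets $S\subseteq G$, with root $G$.

At a node $S$, for each $c\in\{0,\dots,k\}$, sort $S$ by the $c$-th key. Take the key of every $\lceil |S|/b\rceil$-th member as a *splitter*. There are at most $b$ splitters for each $c$. The members whose keys lie in one of the open intervals determined by the splitters form a *slab*. A slab has fewer than $|S|/b$ members.

The children of $S$ are the nonempty slabs, over all $c$. The tree has depth less than $D$, and each function belongs to $k^{O(D)}$ nodes.

For $g\in S$, let $z_c(g)\in\{0,\dots,2b\}$ be the position of its $c$-th key among the splitters. Odd values denote equality with a splitter, and even values denote slabs. A *cell* is a maximal nonempty subset of $S$ on which the vector $z$ is constant. At each node containing $g$, we store the number of its cell and pointers to its records in the children.

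Each node has $O((kb)^3)$ cells. To see this, represent a cell by the set $\{(c,\ell):z_c\ge \ell\}$. A set shattered by these sets has at most one element for each $c$. If four elements with $c_1<c_2<c_3<c_4$ were shattered, two functions would realize the traces $1010$ and $0101$. By (P1), their difference would have four alternating steps. So the VC-dimension is at most three, and Sauer's lemma [19] gives the bound.

Call two cells $\sigma,\sigma'$ of $S$, possibly equal, *separated* if no slab contains both. In that case all differences $g-g'$ with $g\in\sigma$ and $g'\in\sigma'$ have the same pattern, namely the vector of signs of $z(g)-z(g')$.

**Pruning at one node.** Fix $f$ and omit it from the notation. Say that $g$ *prefers* $a$ to $c$ if $(\mu_a(g),a)<(\mu_c(g),c)$ lexicographically. In each cell $\sigma$, choose a representative $r_\sigma$ and compute its entire preference order.

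We maintain lists $L(\sigma)$, initially $\{1,\dots,k\}$. The invariant is that $L(\sigma)$ contains the most preferred index of every member of $\sigma$.

Call $\sigma$ *crowded* if $|L(\sigma)|\ge9$. Its *label* is the ordered tuple of the nine members of $L(\sigma)$ that $r_\sigma$ likes best.

Suppose two separated crowded cells $\sigma,\sigma'$ have the same label. Apply Lemma 4 to their pattern and the nine indices of the label, obtaining $a$ and $c$. For $g\in\sigma$, $g'\in\sigma'$ and $\delta=g-g'$, we have
$$\mu_a(g)\le\mu_a(g')+\max_{B_a}\delta,\qquad \mu_c(g)\ge\mu_c(g')+\min_{B_c}\delta .$$
Hence
$$\mu_c(g)-\mu_a(g)\ \ge\ \mu_c(g')-\mu_a(g'). \tag{1}$$

Since the labels are equal, the two representatives order $a$ and $c$ in the same way.

- If both prefer $a$, then (1) with $g'=r_{\sigma'}$ shows that every member of $\sigma$ prefers $a$ to $c$. Delete $c$ from $L(\sigma)$.
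- If both prefer $c$, then (1) with $g=r_\sigma$ shows that every member of $\sigma'$ prefers $c$ to $a$. Delete $a$ from $L(\sigma')$.

Either deletion preserves the invariant. Repeat, updating labels, until no such pair exists. This takes $(kb)^{O(1)}$ time.

**The table.** For each uncrowded cell, store its list. For each label that still occurs, choose one crowded cell $\sigma_0$ with that label. Every crowded cell with this label, including $\sigma_0$ itself, shares a slab with $\sigma_0$. Store that slab as the cell's entry, and build the table for $f$ recursively in it.

There are at most $k^9$ labels, and each $\sigma_0$ lies in at most $k+1$ slabs. The construction therefore enters at most $k^9(k+1)$ children of any node, and $k^{O(D)}$ nodes in total.

A query looks up the cell of $g$ and either returns its list or descends into the stored slab. Each step takes constant time. ∎

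## 3. Minimizing over sources on a face

Consider a bounded-degree digraph $H$ with positive arc lengths, drawn in a closed disc. Arcs may cross, and the cyclic order of the arcs at each vertex is given. Assume the following.

- The *sources* $1,\dots,m$, with $m\ge2$, lie in this order on the boundary circle. The rest of the drawing lies in the interior.
- Each source has one outgoing arc and no incoming arc.
- Every other vertex is reachable from every source.

Fix an order on the arcs. For a source $y$ and a non-source $v$, let $p_y(v)$ be the first arc, in this order, that ends some shortest path from $y$ to $v$. Following these *parent arcs* backwards gives a shortest path $P_y(v)$.

We call $H$ a *network* if these paths, viewed as curves, satisfy two conditions.

- **(N1)** If $P_y(u)$ meets $P_z(v)$, then $d(y,v)+d(z,u)\le d(y,u)+d(z,v)$.
- **(N2)** Each $P_y(v)$ is simple, and $P_y(v)\cap P_z(v)$ is a common final subpath, possibly just $v$.

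Both conditions hold if there are no crossings. For (N1), exchange tails at a common vertex. For (N2), the same exchange shows that after a common vertex the last arc of either path ends a shortest path from both sources. The fixed order forces these two arcs to agree, and we continue backwards.

**In a network, the functions $g_v(y)=d(y,v)$ form a bitonic family on every interval of sources.** Suppose $\delta=g_u-g_v$ has four alternating steps. They divide the cycle of positions into four arcs. Taking alternately a minimum and a maximum on these arcs gives sources $y_1,y_2,y_3,y_4$ in cyclic order with
$$\max\{\delta(y_1),\delta(y_3)\}<\min\{\delta(y_2),\delta(y_4)\}.$$
The sets $P_{y_1}(u)\cup P_{y_3}(u)$ and $P_{y_2}(v)\cup P_{y_4}(v)$ must meet. Then (N1) gives $\delta(z)\le\delta(y)$ for some $y\in\{y_1,y_3\}$ and $z\in\{y_2,y_4\}$, a contradiction.

Form a binary tree of blocks by repeatedly halving $[1,m]$, with siblings sharing an endpoint. The leaves are the blocks $[i,i+1]$.

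**Lemma 6.** For an $N$-vertex network, one can compute in $O(N\log^2N)$ time a set $A_B$ of non-source vertices for each block $B$, with these properties.

1. The root set contains all non-sources. Each vertex belongs to $O(1)$ sets per level.
2. For each child $B'$ of $B$ and each $v\in A_B$, we know a vertex $v'\in A_{B'}$ and a constant $\lambda$ with $g_v=g_{v'}+\lambda$ on $B'$.
3. For $v\in A_B$ we know $g_v$ at both ends of $B$. We also know the lexicographic rank, within $A_B$, of its list of steps on $B$, omitting the closing step.
4. Any parent arc $p_y(v)$ can be found in constant time.

*Proof.* **A dichotomy.** Suppose $i<j$ and $p_i(v)=p_j(v)$. Let $u\neq v$ be the vertex where $P_i(v)$ and $P_j(v)$ merge. By (N2), $C=P_i(u)\cup P_j(u)$ is a simple curve that splits the disc. Its *inner* side contains the boundary arc running forward from $i$ to $j$.

Apart from $u$, the common path from $u$ to $v$ lies on one side of $C$. The cyclic order of three arcs at $u$ determines which side. Call $v$ *inner* or *outer* for $[i,j]$ accordingly.

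A path to $v$ from a source on the other side meets $C$, so by (N2) it has the same last arc. Thus:

- if $v$ is outer, then $p_y(v)=p_i(v)$ for all $y\in[i,j]$;
- if $v$ is inner, then $p_y(v)=p_i(v)$ for all $y\notin[i,j]$.

In particular, the sources that give $v$ a particular parent arc form a cyclic interval. So $p_y(v)$ changes $O(1)$ times as $y$ increases.

Moreover, $v$ is inner for at most one block per level. Suppose it is inner for $[i,j]$, and let $[i',j']$ be another block of that level with $p_{i'}(v)=p_{j'}(v)$. The paths from $i'$ and $j'$ follow $C$ to $u$ from their first contact with it. Hence the curve $C'$ for $[i',j']$ avoids the inner side of $C$. That side is connected and contains both $v$ and the open boundary arc from $i$ to $j$. This arc is on the outer side of $C'$, so $v$ is too.

**Construction.** For a child $B'=[i,j]$ of $B$, obtain $A_{B'}$ from $A_B$ by deleting every $v$ that has $p_i(v)=p_j(v)$ and is outer. The preceding paragraphs prove property 1.

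Every non-source outside $A_B$ has one *fixed* parent arc for all sources in $B$. Its tail is not a source, since $B$ has at least two sources. Following fixed arcs backwards therefore leads to $A_B$. Applied to $B'$, this gives property 2.

To compute these objects, maintain a graph $H_B$ on $A_B$ and the sources in $B$. For every arc $uv$ of $H$ with $v\in A_B$, other than an arc from a source outside $B$, it has one arc. That arc represents the possibly empty path of fixed arcs leading to $u$, followed by $uv$. It stores this path's length and its first and last arcs.

The graph $H_B$ has size $O(|A_B|+|B|)$. It preserves distances and parent arcs from the sources in $B$. Run Dijkstra's algorithm in $H_B$ from both ends of $B'$, and traverse the forest of common parent arcs. This yields the merge vertices, their side tests, the maps in property 2, and $H_{B'}$. The cost is $O(N\log N)$ per level.

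The step list of $g_v$ on $B$ is the concatenation of two step lists from the children. The ranks in property 3 are therefore computed bottom-up by sorting pairs. Finally, if $p_i(v)\ne p_{i+1}(v)$ then $v\in A_{[i,i+1]}$. So all parent changes are found at the leaves, which gives property 4. ∎

**Proposition 7.** Let $H$ be a network with at most $N$ vertices and $m$ sources.

(a) Given a second such network, with distances $d'$, one can preprocess in $O(N^{1+\varepsilon})$ time so that $\min_y(d'(y,s)+d(y,t))$ is found in $O(1)$ time for any non-sources $s,t$.

(b) Given $q$ arbitrary functions $f_1,\dots,f_q$ on the sources, one can preprocess in $O((N+qm)N^\varepsilon)$ time so that $\min_y(f_s(y)+d(y,t))$ is found in $O(1)$ time.

In both cases a minimizing $y$ is also returned.

*Proof.* Let $D$ be a large constant and $b=\lceil N^{1/D}\rceil$. Let $k$ be the least power of two that is at least $N^{1/D^2}$. Retain the leaves of the block tree and the blocks whose depth is a multiple of $\log_2k$. The resulting tree has degree at most $k$ and depth at most $D^2$. Compose the maps of Lemma 6 accordingly.

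For a retained block $B$, let $G_B=\{g_t:t\in A_B\}$. In case (a), let $F_B$ be the corresponding family of the second network. In case (b), let $F_B$ consist of the $q$ given functions. On each child of $B$, every member of $F_B$ or $G_B$ is a known translate of a member of the child's family.

We support the query $\min_B(f+g)$, for $f\in F_B$ and $g\in G_B$, bottom-up. At a leaf we compare two values. At any other block we apply Lemma 5 to $G_B$ and build a table for every $f\in F_B$. Property 3 of Lemma 6 supplies the key comparisons. The children's structures, already built, evaluate $\mu_c$.

A query obtains its shortlist and recurses into at most eight children. It takes $O(D\,8^{D^2})$ time.

The families have total size $O(N)$ in case (a) and $O(N+qm)$ in case (b). Each member costs $k^{O(D)}b^{O(1)}=O(N^{O(1/D)})$ preprocessing time. Choose $D=\Theta(1/\varepsilon)$. ∎

## 4. A constant-time oracle for domains

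The following model covers both planar graphs and the geometric instances we need.

A *domain* $X$ is a connected subset of the plane made of two parts.

- A region $U$, which is a finite, possibly empty, union of closed axis-parallel rectangles of positive area.
- Finitely many *wires*. These are simple curves of positive length that meet $U$ and one another only at their ends.

The set $V$ of *vertices* contains all wire ends and corners of $U$, and possibly further points of $U$. Only $O(1)$ wires end at each vertex. The *size* of $X$ is $N=|V|$.

Paths follow wires and axis-parallel segments in $U$. If $U=\emptyset$, wire lengths are arbitrary. Otherwise each wire is polygonal and has its $L_1$ length, so an axis-parallel segment is the unique shortest path between its ends. The algorithms use only a wire's length, its ends, and its place in the cyclic order at each end.

We will also cut a domain open along a shortest path. The two banks are regarded as infinitesimally apart and remain joined at the ends of the path. The ends and bends of the path become vertices. A piece of bank with no area beside it becomes a wire. Lemmas 8 and 9 apply to cut domains too, with "in $U$" meaning "in $U$ and not crossing the cut".

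### 4.1 A sparse graph

A *link* is a wire, or a monotone path between opposite corners of a possibly degenerate axis-parallel rectangle in $U$.

**Lemma 8.** Any $p,q\in U\cup V$ are joined by a shortest path that is a chain of links whose intermediate endpoints are vertices.

*Proof.* Any given path lies in a finite graph formed by the wires and the parts in $U$ of finitely many horizontal and vertical lines. Include the lines through $p$, $q$ and all vertices. In this graph, take a shortest $p$–$q$ path that contains as many members of $V$ as possible. Split it at these members. Each portion is a wire or lies in $U$.

At a turn inside a portion, $U$ is locally a disc or a half-disc. The grid cell spanned by the two steps at the turn therefore lies in $U$, and we can exchange the steps. The new path is again shortest, hence simple. By maximality, its new turning point is not in $V$.

Repeating this shows that every interleaving of the portion's horizontal and vertical steps is a shortest path. The interleaving with all horizontal steps first cannot backtrack. So all horizontal steps have one direction, and likewise all vertical steps. The exchanges sweep out the portion's bounding rectangle, which therefore lies in $U$.

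Thus every path is at least as long as a chain of links without repeated vertices. Such chains have only finitely many possible lengths, so one of them is a shortest path. ∎

**Lemma 9.** In $O(N\log^2N)$ time one can build a bounded-degree graph $H$, drawn in $X$, with $O(N\log N)$ nodes including $V$, such that $d_H=d_X$ for *all* pairs of nodes. Its edges are wires and axis-parallel segments. Two edges meet only at a common end or at a horizontal–vertical crossing.

*Proof.* Build a balanced binary search tree on the abscissae of $V\cap U$, counting each as its own ancestor. Start with the nodes $V$. For every $v\in V\cap U$, add each point $u$ such that

- $x(u)$ is an ancestor of $x(v)$, and
- $vu$ is a horizontal segment in $U$ with no vertex in its interior.

Ancestry is transitive, so applying this rule to the added nodes produces nothing new.

The edges are the wires, together with the axis-parallel segments in $U$ that join two nodes and contain no other node. Sorting and plane sweep construct them in the stated time.

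We prove $d_H(u,v)=d_X(u,v)$ by induction over pairs of nodes ordered by distance. If some shortest path contains a third node, split it there. Otherwise, by Lemma 8, a single link is a shortest path. If it is a wire or a segment, it is an edge.

In the remaining case, $u$ and $v$ span a nondegenerate rectangle in $U$. Let $a$ be the lowest common ancestor of $x(u)$ and $x(v)$. The path
$$u\to(a,y(u))\to(a,y(v))\to v$$
is shortest, so it has no vertex in its interior. Both middle points are then nodes. At least one of them differs from $u$ and $v$, a contradiction. ∎

### 4.2 Paths that meet a given shortest path

**Lemma 10.** Let $H$ be the graph of Lemma 9 for $X$. Let $\pi$ be a shortest path in $X$ consisting of $O(N\log N)$ segments and wires. After $O(N^{1+\varepsilon})$ preprocessing, one can return in $O(1)$ time, for any $s,t\in V$, the length of an $s$–$t$ walk. This length equals $d_X(s,t)$ whenever some shortest $s$–$t$ path of $H$ meets $\pi$.

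*Proof.* If $\pi$ is a point, store the distances from it. Otherwise choose as *portals* the ends of $\pi$ and, for each edge of $H$ meeting $\pi$, one common point. For a wire, choose one of its ends. Orthogonal ray shooting finds these $O(N\log N)$ points in near-linear time. It suffices to compute
$$\min_{y\text{ a portal}}\bigl(d_X(s,y)+d_X(y,t)\bigr).\tag{2}$$

Cut $X$ open along $\pi$ to obtain $X'$. Make the copies $y^L,y^R$ of each portal vertices. Identify a vertex of $V$ on $\pi$ with its left copy. A shortest path from $s$ to $y$ may follow $\pi$ from its first contact with $\pi$, so
$$d_X(s,y)=\min\{d_{X'}(s,y^L),\,d_{X'}(s,y^R)\}.$$

Build the graph $H'$ of Lemma 9 for $X'$, and direct each edge both ways. Attach a source to each left portal copy by a unit-length arc from inside the slit. On the sphere, the complement of a thin disc inside the slit is a disc with these sources in order on its boundary. Do the same separately for the right copies.

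If these two drawings are networks, four applications of Proposition 7(a) compute (2), after subtracting the two source arcs. It remains to check (N1) and (N2).

Condition (N1) follows by exchanging tails in $X'$ and using $d_{H'}=d_{X'}$.

For (N2), the paths are shortest in $X'$, hence simple. Let $q$ be the first vertex of the longest common final subpath of $P_i(v)$ and $P_j(v)$, where $i\neq j$. The arcs $e_i,e_j$ by which they enter $q$ are different. Suppose the paths share a point $z$ before $q$. Both tails from $z$ to $q$ are shortest paths.

If $z$ is interior to $e_i$, the other tail also follows $e_i$. For a wire this is immediate. For a segment it holds because a shortest path from $z$ to $q$ must be straight. This gives $e_i=e_j$, a contradiction. The case where $z$ is interior to $e_j$ is symmetric.

Otherwise both arcs lie entirely in the tails. Exchanging tails and using $d_{H'}=d_{X'}$ shows that each arc ends a shortest path from both $i$ and $j$. The fixed order on arcs again gives $e_i=e_j$, a contradiction. ∎

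### 4.3 Separators

**Theorem 11.** A domain of size $N$ can be preprocessed in $O(N^{1+\varepsilon})$ time so that distances between vertices are found in $O(1)$ time. A shortest path can be listed in constant time per segment or wire.

*Proof.* Let $N_0$ be the original size, and fix $\kappa=\lceil N_0^\varepsilon\rceil$ throughout a recursion. If the current size $N$ is at most $\kappa$, store a shortest path tree of $H$ from every vertex. Otherwise put $M=N\log N$ and proceed as follows.

**A plane skeleton.** Take a shortest path tree of $H$ from any root. For each vertical tree edge crossed by horizontal tree edges, delete its part from the parent end to the last crossing, and attach the remainder at that crossing. Both routes to a crossing are shortest. The result is therefore a plane tree $T$ of size $O(M)$ that contains all nodes and whose root paths are shortest paths.

Add the wires and the boundary of $U$. From each vertex of $T$ in $U$, extend horizontal rays through the interior of $U$, in the directions not already occupied, until they hit $T$ or the boundary. This gives a connected plane graph $K$ of size $O(M)$. Its faces inside $U$ have no reflex angles, so they are rectangles.

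Extend $T$ to a spanning tree of $K$ by attaching each ray endpoint not already on $T$ along its ray. Every root path is now a union of at most two shortest paths. Plane sweeps perform these steps in near-linear time.

**Clusters.** Triangulate each face of $K$ by joining a new centre to all its corners with *spokes*. Add one spoke per face to the spanning tree. The non-tree edges form a spanning tree of the dual graph, of maximum degree three.

A tree of maximum degree three with $O(M)$ nodes can be partitioned in linear time into $O(\kappa)$ connected *clusters*, each with $O(M/\kappa)$ nodes and at most three edges leaving it [9]. Apply this to the dual tree.

Each dual edge leaving a cluster $C$ corresponds to a non-tree edge $e$ and its fundamental cycle. Every triangle outside $C$ is separated from $C$ by one of these at most three cycles. Let $\Pi_C$ contain, for each of these cycles:

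- the at most four shortest paths making up the two root paths that cover its tree edges in $K$;
- the edge $e$, if it is a segment of $K$ in $U$;
- the four sides of the face containing $e$, if $e$ is a spoke of a rectangle in $U$.

Thus $\Pi_C$ consists of $O(1)$ shortest paths. A path between vertices of $X$ that meets one of the cycles also meets a member of $\Pi_C$. Indeed, to meet a wire it must meet an end of the wire, and to enter a rectangle it must meet a side.

Let $X_C$ consist of the edges of $K$ belonging to triangles of $C$, together with the rectangles of $U$ all of whose triangles belong to $C$. Its components are domains of total size $O(M/\kappa)$. Their vertices are the vertices of $K$ they contain, and edges bordering no retained rectangle become wires.

We claim that a path between vertices of $X$ that starts in a triangle of $C$ and avoids $\Pi_C$ stays in $X_C$. It avoids the cycles, so it touches only triangles of $C$. If it entered a rectangle having triangles both inside and outside $C$, some spoke of that rectangle would lie on one of the cycles. The sides of that rectangle would then belong to $\Pi_C$, and the path would have met them. This proves the claim.

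**The oracle.** Build Lemma 10 for every path in every $\Pi_C$, and recurse on the components of every $X_C$. For each vertex, store one cluster having a triangle that contains it. For each vertex and cluster, store the component of $X_C$ containing the vertex, if any.

Given $s\neq t$, take the cluster $C$ stored for $s$. Query the structures of $\Pi_C$. If $s$ and $t$ lie in the same component of $X_C$, also query that component recursively. Return the minimum.

Every candidate is the length of a walk in $X$. A shortest $s$–$t$ path of $H$ either meets $\Pi_C$ or stays in $X_C$, so the answer is exact.

Each recursive call has size $O(N\log N/\kappa)$, so the depth is $O(1/\varepsilon)$. The total size grows by a factor $O(\log N_0)$ per level. An instance of size $N$ costs $O(\kappa N^{1+\varepsilon})$ apart from its recursive calls. The total cost is $O(N_0^{1+3\varepsilon})$, and we rescale $\varepsilon$. Paths are listed using the minimizing portal and property 4 of Lemma 6. ∎

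**Proof of Theorem 2.** Treat components separately. Replace high-degree vertices by trees of zero-length edges, preserving planarity. Add an infinitesimal to every length to make it positive. This is legitimate because lengths are only added, subtracted and compared, so they may be lexicographically ordered pairs. The graph is now a domain with $U=\emptyset$, and Theorem 11 applies. ∎

## 5. Polygonal domains: proof of Theorem 1

We use the following known results.

- Horizontal and vertical trapezoidal decompositions can be computed in linear time for a simple polygon [4], and in $O(n+h\log^2h)$ time for $\mathcal P$ [2].
- With linear further preprocessing they support point location, and hence axis-parallel ray shooting, in $O(\log n)$ time [14].
- A simple polygon can be preprocessed in linear time for two-point $L_1$ queries in $O(\log n)$ time, with paths listed in additional linear time [1].

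The last result settles $h=0$, so assume $h\ge1$.

### 5.1 Rooms and gates

A *bar* is a maximal horizontal segment of $\mathcal P$ through a polygon vertex. The bars are disjoint and cut $\mathcal P$ into trapezoids. The graph with bars as nodes and trapezoids as edges is connected and loopless. It has maximum degree three and cycle rank $h$.

Repeatedly delete nodes of degree one. At most $2h-2$ nodes of degree three remain. Select them, or select any one remaining node if there are none. On each chain that leaves a selected node and returns to that same node, select one further node. This selects $O(h)$ bars.

The closures of the components of $\mathcal P$ minus the selected bars are the *rooms*. Each room is a tree of trapezoids forming a simple polygon. It meets the selected bars in one or two horizontal edges, its *doors*, which lie on different bars. The rooms have total complexity $O(n)$.

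The next lemma is a standard property of the $L_1$ metric in a simple polygon; compare [1, 5].

**Lemma 12.** Let $e$ be a horizontal edge of a simple polygon $R$. Every $p\in R$ has a *gate* $p^*\in e$ such that
$$d_R(p,q)=d_R(p,p^*)+|p^*q|\qquad\text{for all }q\in e.$$
The map $p\mapsto p^*$ is continuous. On trapezoids of the vertical decomposition that have a side on $e$, it is the vertical projection. On every other trapezoid it is constant.

*Proof.* From each interior point $x$ of $e$, draw the vertical chord into $R$ up to the first boundary point. These chords are disjoint, and each splits $R$ into a left and a right part. Let $p^*$ be the threshold on $e$ at which $p$ passes from the right part to the left part. It may be an end of $e$.

If $x$ is strictly between $p^*$ and $q$, every $p$–$q$ path meets the chord at $x$. From there, the route through $x$ to $q$ is monotone and hence shortest. So $d_R(p,q)=d_R(p,x)+|xq|$. Letting $x$ tend to $p^*$ proves the identity.

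Applying the identity to two points and each other's gates gives $|p^*q^*|\le d_R(p,q)$, so the map is continuous. A point on a chord has the foot of that chord as its gate. The interior of a trapezoid with no side on $e$ meets no chord, so the gate is constant there. ∎

One traversal of the vertical decomposition computes the constant values, by continuity. Gates can then be found by point location.

### 5.2 Reduction to size $O(h)$

We build a domain $X\subseteq\mathcal P$ from the selected bars and one connection for each room $R$ with two doors $e,e'$.

Let $J$ be the set of abscissae of vertical segments in $R$ joining $e$ to $e'$. Since $R$ is simply connected, it contains the rectangle between any two such segments. Thus $J$ is empty or a closed interval. By Lemma 12, the gate map from $e$ to $e'$ is the vertical projection over $J$ and is locally constant elsewhere.

**If $J$ has positive length,** add the rectangle over $J$ between the doors. Any $p\in e$ reaches its gate on $e'$ by moving along $e$ to the nearest abscissa in $J$ and then moving vertically. This path is monotone, so it is shortest.

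**Otherwise** the gate map is a constant $a'\in e'$. Let $a$ be the gate of $a'$ on $e$. For $p\in e$ and $q\in e'$,
$$d_R(p,q)=|pa|+d_R(a,a')+|a'q|.$$
Add a shortest $a$–$a'$ path in $R$ as a wire. The formula shows that it meets the doors only at its ends.

Parts of selected bars that border no rectangle also become wires. The domain $X$ has size $O(h)$, and given the decompositions it is built in $O(n)$ time.

Split any path of $\mathcal P$ at the selected bars. A portion that returns to the same bar can be replaced by a segment of that bar. A portion between two doors can be replaced as above. Hence
$$d_X(p,q)=d_{\mathcal P}(p,q)\quad\text{for all points }p,q\text{ on selected bars.}$$

### 5.3 A constant number of gateways

Let $V$ and $U$ be the vertices and region of $X$. Let $x_0<\dots<x_{M-1}$ be the abscissae of $V\cap U$. Fix a large constant $D$ and put $\beta=\max\{2,\lceil M^{1/D}\rceil\}$.

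For each $v\in V\cap U$ with abscissa $x_i$, and each $\ell\in\{0,\dots,D\}$, consider the indices $a$ with
$$\beta^\ell\mid a\qquad\text{and}\qquad |a-i|\le\beta^{\ell+1}.$$
Add the point $(x_a,y(v))$ if the horizontal segment from $v$ to it lies in $U$. The enlarged vertex set $V^+$ has size $O(h^{1+1/D})$. Build Theorem 11 for $X$ with vertex set $V^+$. With suitable constants this costs $O(h^{1+\varepsilon})$.

Let $p$ lie on a selected bar. If $p\notin U$, its *gateways* are the ends of a horizontal wire containing it. If $p\in U$, they are defined as follows.

1. For each $\ell$, take the nearest abscissa $x_a$ with $\beta^\ell\mid a$ on each side of $x(p)$, allowing equality.
2. On each of these vertical lines, take the nearest point of $V^+\cap U$ at or above $y(p)$, and the nearest at or below.
3. Keep such a point if the horizontal-then-vertical path from $p$ to it lies in $\mathcal P$.

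There are $O(1)$ gateways. Binary search and ray shooting find them in $O(\log n)$ time.

**Lemma 13.** For every $v\in V$, some gateway $g$ of $p$ satisfies $d_X(p,v)=\|p-g\|_1+d_X(g,v)$.

*Proof.* This is clear if $p\notin U$. If $p\in V\cap U$, then $p$ is its own gateway. Otherwise, by Lemma 8, it suffices to treat the case where $p$ and $v$ span a rectangle in $U$. Suppose $x(v)=x_i\ge x(p)$; the other case is symmetric.

Let $a_0\le i$ be the least index with $x_{a_0}\ge x(p)$, and let $a_\ell$ be $a_0$ rounded up to a multiple of $\beta^\ell$. Choose the largest $\ell\le D$ with $a_\ell\le i$.

If $\ell<D$, then $i<a_{\ell+1}\le a_\ell+\beta^{\ell+1}$. If $\ell=D$, then $i-a_\ell<M\le\beta^D$. In both cases $(x_{a_\ell},y(v))\in V^+$. The monotone path
$$p\to(x_{a_\ell},y(p))\to(x_{a_\ell},y(v))\to v$$
lies in the rectangle. The first point of $V^+$ on its vertical part is a gateway. ∎

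For points $p,q$ on selected bars, take the minimum of
$$\|p-g\|_1+d_X(g,g')+\|g'-q\|_1$$
over their gateways $g,g'$. Include also $\|p-q\|_1$ if the horizontal-then-vertical path from $p$ to $q$ lies in $\mathcal P$. All these values are lengths of walks in $\mathcal P$.

If a shortest $p$–$q$ path in $X$ contains a vertex of $V$, Lemma 13 shows that the minimum is exact. If none does, then by Lemma 8 the points lie on one horizontal wire or span a rectangle in $U$, and the extra candidate is exact. So $d_{\mathcal P}(p,q)$ is found in $O(\log n)$ time.

### 5.4 The query

Locate rooms $R_s$ and $R_t$ containing $s$ and $t$, and find the gates of $s$ and $t$ on their doors. Evaluate
$$d_{R_s}(s,p)+d_{\mathcal P}(p,q)+d_{R_t}(q,t)$$
for the at most four pairs of gates $p,q$. If $R_s=R_t$, evaluate also $d_{R_s}(s,t)$. Return the minimum.

A shortest path that meets no selected bar stays in one room. Any other shortest path can be routed through a gate at its first and last doors, by Lemma 12. The answer is therefore exact, and it takes $O(\log n)$ time.

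The path is listed using Theorem 11, the stored wires, and the structures for the rooms. The total preprocessing time and space are $O(n+h^{1+\varepsilon})$. ∎

## 6. Planar digraphs: proof of Theorem 3

We use Proposition 7(b) in the decomposition behind the $n^{4/3}$-space oracle of [3].

By standard transformations (see [18]), assume that $G$ is triangulated, has bounded degree, and contains every edge in both directions. Missing arcs receive a symbolic infinitely large length, and all arcs receive an extra infinitesimal.

Compute an $r$-division with $r=n^{2/3}$ in linear time [16]. It covers the edges by $O(n/r)$ connected regions, each with $O(r)$ vertices. A region $R$ has $O(1)$ *holes*, which are its faces that are not faces of $G$. It has $O(\sqrt r)$ *boundary vertices*, which are incident to edges outside $R$ and lie on the holes.

For each hole of $R$, form two crossing-free networks.

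- The first is $R$, with a source attached to each boundary vertex on the hole.
- The second is the part of $G$ in the closed hole, cut open along the hole's boundary walk. It has a source attached to each copy of a boundary vertex.

Each network has $O(\sqrt r)$ sources. We subtract the lengths of the source arcs from all answers, and handle a single source by storing its distances.

For every $s\in R$, put $f_s(y)=d_G(s,y)$. To compute these functions, first find the distances between boundary copies inside each hole. Klein's structure [15] does this with $O(n\log n)$ preprocessing and $O(\log n)$ time per pair. Add these $O(r)$ distances to $R$ as arcs, and run Dijkstra's algorithm backwards from each boundary vertex.

Now apply Proposition 7(b) to both networks of every hole. The cost per region is $O((n+r^{3/2})n^\varepsilon)$, for a total of $O(n^{4/3+\varepsilon})$.

Given $s$ and $t$, choose a region $R$ containing $s$. A table records whether $t\in R$ and, if not, which hole contains it.

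- If $t\notin R$, a shortest path stays in that hole after its last vertex in $R$. The hole's second network gives the distance.
- If $t\in R$ and a shortest path visits a boundary vertex, it stays in $R$ after its last such visit. One of the first networks gives the distance.
- Otherwise a shortest path stays in $R$, and a recursive oracle for $R$ gives the distance.

For $t\in R$ we return the minimum over the last two cases.

After three levels of recursion the regions have size $O(n^{8/27})$. We store all distances within them, at total cost $O(n^{35/27}\log n)=O(n^{4/3})$. The second and third levels cost no more than the first. Each query makes $O(1)$ constant-time calls. ∎

## 7. Open questions

We do not know whether the factor $h^\varepsilon$ in Theorem 1 can be made polylogarithmic, or whether the exponent $4/3$ in Theorem 3 can be lowered to $1$. The proofs do not cover Euclidean geodesics or the weighted-region variant of [5].
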